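\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\diam}{\operatorname{diam}}

\title[A continuum limit of the random-field Ising model]{A continuum limit for the ground state of the planar random-field Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Motivated by the question of Otto-Palmieri whether the cut-off can be removed for curves in a Brownian potential, we study the model from which their problem derives: the zero-temperature random-field Ising model on $\mathbb{Z}^2$ with disorder strength $\eps\downarrow0$. We identify a length $L(\eps)$ such that the ground state, rescaled by $L$, converges along subsequences to a non-trivial random set, which is a function of the white noise alone. Its boundary has dimension one, but infinite length near each of its points. The Hamiltonian itself $\Gamma$-converges, without any additive counterterm.

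\smallskip

The key estimate is that the effective surface tension on scale $r\ll L$ is comparable to $\ln^{3/4}(L/r)$, uniformly in $\eps$. In particular, the passage from order to disorder takes place within a bounded factor of $L$, whereas Ding-Wirth located it between $\exp(\eps^{-4/3}/C)$ and $\exp(C\eps^{-4/3})$. We do not prove that the limit is unique.
\end{abstract}

\maketitle

\tableofcontents

\section{The main result}

\subsection{Problem setting: Hamiltonian and configuration space}

A length is called dyadic if it is an integer power of $2$, and a square is called dyadic if its corners are dyadic rationals. Given a dyadic mesh $\delta$, a \emph{cell} is a square of the grid $\delta\mathbb{Z}^2$, and a \emph{configuration} $A$ is a union of cells, which we think of as the set of plus spins. For a white noise $\xi$ on $\R^2$ we write $W(f):=\int f\xi$ and $W(A):=W(1_A)$. We denote by $P(u,\Omega)$ the mass of $|\partial_1u|+|\partial_2u|$ in the interior of $\Omega$, we put $P(A,\Omega):=P(1_A,\Omega)$, and we omit $\Omega=\R^2$. The Hamiltonian and its version with free boundary conditions are
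\begin{align}\label{ham}
H(A):=\eps^{-1}P(A)-W(A),\qquad H_\Omega(A):=\eps^{-1}P(A,\Omega)-W(A\cap\Omega).
\end{align}
Up to an additive constant, $(2\eps/\delta)H$ is the usual $-\sum_{u\sim v}\sigma_u\sigma_v-\eps\sum_vh_v\sigma_v$, with the independent standard Gaussians $h_v=W(v)/\delta$.

\medskip

For a square $\Lambda$, let $A^-_\Lambda$ and $A^+_\Lambda$ be the minimizers among configurations that are empty, respectively full, outside $\Lambda$. It is classical that $A^-_\Lambda\subset A^+_\Lambda$, that both increase with the field, and that $A^-_\Lambda$ increases and $A^+_\Lambda$ decreases with $\Lambda$. By \cite{AW}, they almost surely have a common limit $A_\eps$ as $\Lambda\uparrow\R^2$. This is the unique \emph{ground state}, i.~e.~the unique minimizer with respect to bounded modifications.

\subsection{Scale invariance in law and the choice of units}

Under dilations, both $P$ and (in law) $W$ scale like a length. Hence the mesh is only a choice of units, which we now make. Consider the gain
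\begin{align}\label{gain}
N(Q):=-\min_AH_Q(A)\ge0
\end{align}
in a square $Q$ of side $r$. The ratio $\E N(Q)/r$ only depends on $\eps$ and $r/\delta$. For $r=\delta$ it equals $(2\pi)^{-1/2}<1$, and for fixed $r/\delta$ it tends to this value as $\eps\downarrow0$. For fixed $\eps$ it diverges with $r/\delta$, because a positive fraction of the cells gains energy on its own. We let $L=L(\eps)$ be the largest power of $2$ such that the ratio is $\le1$ for all dyadic $r/\delta\in[1,L]$. Then $L\uparrow\infty$ as $\eps\downarrow0$. From now on
\begin{align*}
\delta:=1/L(\eps),
\end{align*}
and the same $\xi$ is used for all $\eps$. In these units, for squares $Q$ of dyadic side $r$,
\begin{align}\label{unit}
\E N(Q)\le r\quad\mbox{if }\delta\le r\le1,\qquad\E N(Q)>2\quad\mbox{if }r=2.
\end{align}

\subsection{Statement of main result}

We write $\lesssim$ for $\le C$ with a universal constant, and $\sim$ for both $\lesssim$ and $\gtrsim$. The letters $c,C$ stand for positive universal constants, and $\eps$ is always small. For a measurable set $A$, $\partial A$ is the support of $\nabla1_A$.

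\begin{theorem}\label{T:1}
Every sequence $\eps\downarrow0$ has a subsequence along which $A_\eps$ converges to a random set $A_*\subset\R^2$, almost surely in $L^1_{\rm loc}$. Moreover $\partial A_\eps\to\partial A_*$ in probability, locally in the Hausdorff sense. The limit has the following properties.
\begin{itemize}
\item[(i)] It is a measurable function of $\xi$ that commutes with every translation and with the symmetries of the square, and $\xi\mapsto-\xi$ turns it into its complement. Almost surely $\partial A_*\neq\emptyset$.
\item[(ii)] Almost surely, every bounded part of $\partial A_*$ can be covered by $O(r^{-1}\ln^C\frac1r)$ squares of side $r$, as $r\downarrow0$.
\item[(iii)] Almost surely, $A_*$ has infinite perimeter in every open set that meets $\partial A_*$.
\end{itemize}
\end{theorem}

By (ii) and (iii), the domain walls have dimension one but are not those of a classical variational problem. We expect that $A_*$ is unique up to dilations, that it is isotropic in law, and that its correlations decay exponentially. None of these three statements is proved here, and we only treat zero temperature.

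\subsection{Refinements of the main result: a single length scale and a running surface tension}

Let $\Lambda_R:=[-R,R]^2$, and measure the influence of the boundary by
\begin{align*}
m(R):=\PP\big(\mbox{the cell $[0,\delta]^2$ lies in }A^+_{\Lambda_R}\setminus A^-_{\Lambda_R}\big).
\end{align*}
Recall that $R=1$ corresponds to $L$ lattice spacings.

\begin{theorem}\label{T:2}
We have $\ln L\sim\eps^{-4/3}$. Uniformly in $\eps$, for dyadic $R$,
\begin{align}
-\ln\big(1-m(R)\big)&\sim\ln^{3/2}(1/R)&&\mbox{for }8\delta\le R\ll1,\label{uv}\\
m(R)&\lesssim(\ln\ln R)^{-1/2}&&\mbox{for }R\gg1.\label{ir}
\end{align}
\end{theorem}

The next theorem explains why no trace of $\eps$ is left. A \emph{$\rho$-square} is a square of the grid $\rho\mathbb{Z}^2$, and $\Pi_k$ denotes averaging over $2^{-k}$-squares. Seen at resolution $2^{-k}$, the model lies between two copies of itself in which $\eps^{-1}$ is replaced by $ck^{3/4}$ and by $Ck^{3/4}$.

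\begin{theorem}\label{T:3}
Let $\Omega$ be a dyadic square, and let $\eps$ be small depending on $\Omega$. There is a random $k_0$ with $\PP(k_0>k)\le C_\Omega\exp(-ck^{3/2})$ such that for $k_0\le k\le\log_2L$:
\begin{itemize}
\item[(a)] every configuration $A\subset\Omega$ satisfies
\begin{align}\label{low}
H_\Omega(A)\ge ck^{3/4}P(\Pi_k1_A,\Omega)-W(\Pi_k1_A);
\end{align}
\item[(b)] for every union $G\subset\Omega$ of $2^{-k}$-squares there is a configuration $A$ with $G\subset A\subset G+\Lambda_{2^{1-k}}$ and $H(A)\le Ck^{3/4}P(G)-W(G)$.
\end{itemize}
\end{theorem}

Finally, the limit again solves a variational problem.

\begin{theorem}\label{T:4}
The subsequence in Theorem \ref{T:1} can be chosen such that the following holds almost surely, for every dyadic square $\Lambda$. The functional $H$, set to $+\infty$ except on configurations contained in $\Lambda$, $\Gamma$-converges with respect to $L^1$ to a functional $\mathcal H_\Lambda$ on the measurable subsets of $\Lambda$. This limit depends only on $\xi|_\Lambda$, and
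\begin{align}\label{shift}
\mathcal H_\Lambda[\xi+f](A)=\mathcal H_\Lambda[\xi](A)-\int_Af\quad\mbox{for all }f\in L^2.
\end{align}
It has compact sublevel sets and a unique minimizer. It is finite on a dense family of sets, but infinite on every non-null set of finite perimeter. As $R\uparrow\infty$, the minimizer of $\mathcal H_{\Lambda_R}$ increases to $A_*$.
\end{theorem}

\begin{corollary}\label{C:1}
{\rm(i)} For every $m_0\in(0,1)$, the number of lattice spacings at which $m$ falls below $m_0$ is comparable to $L$, with constants that only depend on $m_0$.

{\rm(ii)} Add the term $-h\sum_v\sigma_v$, $h=h(\eps)>0$, to the usual Hamiltonian. As $\eps\downarrow0$, the magnetization tends to $0$ if $hL/\eps\to0$, and to $1$ if $hL/\eps\to\infty$.

{\rm(iii)} There is no disorder chaos: for an independent copy $\xi'$ of $\xi$,
\begin{align*}
\lim_{t\downarrow0}\limsup_{\eps\downarrow0}\E\big|\big(A_\eps[\xi]\,\triangle\,A_\eps[\sqrt{1-t^2}\,\xi+t\xi']\big)\cap\Lambda_1\big|=0.
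\end{align*}
\end{corollary}

\section{Motivation and context}

\subsection{Aizenman-Wehr on the absence of order}

Imry and Ma \cite{IM} predicted, and Aizenman and Wehr \cite{AW} proved, that an arbitrarily weak random field destroys order in the plane. For fixed $\eps$, the influence of the boundary was shown to decay like an inverse square root of a double logarithm by Chatterjee \cite{Ch}, like a power by Aizenman-Peled \cite{AP}, and exponentially by Ding-Xia \cite{DX} and Aizenman-Harel-Peled \cite{AHP}. The constants in these results degenerate as $\eps\downarrow0$; for instance, the bound of Bar-Nir \cite{BN} on the length of exponential decay is $\exp\exp(C\eps^{-2})$. Our proof of (\ref{ir}) follows \cite{AW,Ch,AP}. What is new in it is the uniformity in $\eps$, which comes from replacing the bare surface tension by the effective one.

\subsection{Leighton-Shor and Ding-Wirth on the exponent \texorpdfstring{$3/4$}{3/4}}

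Ding and Wirth \cite[Theorem 1.1]{DW} proved that the logarithm of the length in Corollary \ref{C:1}(i) is of order $\eps^{-4/3}$. This leaves open whether two values of $m_0$ give lengths that differ by a power of $L$, in which case there would be no scale on which to take a limit.

\medskip

Their result is tied to a lattice version of the matching theorem of Leighton and Shor \cite{LS}, see also Talagrand \cite{T}. It is the only non-classical input of this paper. For a square $Q$ made of $n\times n$ many $\rho$-squares, let
\begin{align*}
I(Q,\rho):=\max\{\,|W(G)|/P(G)\,:\,\emptyset\neq G\subset Q\mbox{ a union of $\rho$-squares}\,\}.
\end{align*}
Its law depends on $n$ only. By \cite[Theorem 1.6, Proposition 2.2 and the reduction to simply connected sets that follows it]{DW},
\begin{align}\label{LS}
\E I(Q,\rho)\sim\ln^{3/4}n\quad\mbox{for }n\ge2,
\end{align}
and for $n\gg1$ the lower bound also holds without the absolute value. By the coarea formula, $|W(u)|\le I(Q,\rho)P(u)$ for every $u$ that is supported in $Q$ and constant on $\rho$-squares.

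\subsection{Otto-Palmieri on the contribution of each scale}

Otto, Palmieri and Wagner \cite{OPW} studied the geometric linearization of (\ref{ham}), in which a domain wall is a graph and the perimeter is replaced by the Dirichlet energy; see Ried-Wagner \cite{RW} for the underlying regularity theory. Otto and Palmieri \cite{OP} showed that its maximal action per length is $a^*\ln l+O(1)$, where $l$ is the ratio of the largest to the smallest scale. They asked whether the cut-off can be removed, and whether there is disorder chaos. Theorem \ref{T:4} and Corollary \ref{C:1}(iii) address these questions for the nonlinear lattice model.

\medskip

Their result suggests the following heuristic, in the spirit of Binder's scale-dependent surface tension \cite{Bi}. Each unit of logarithmic scale lowers an isotropic tension $\tau$ by $a^*\tau^{-1/3}$. Hence $\tau^{4/3}$ is affine in $\ln r$, and $\tau\sim\ln^{3/4}(L/r)$ if $L$ is the scale at which the tension is used up.

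\medskip

For the isotropic polygonal analogue of $I$, this iteration was carried out by Cheng, Otto and Palmieri \cite{COP}; see \cite{COPW} for matching. They identified the constant in (\ref{LS}) and bounded the fluctuations by $(\ln\ln n)\ln^{-1/4}n$. Heuristically, this locates the first favorable droplet up to $O(\ln\ln L)$ dyadic scales, and it is the closest earlier result to Theorem \ref{T:2}. A continuum limit needs the precision $O(1)$. We get it by counting scales downwards from an implicitly defined $L$, rather than upwards from the lattice. Then estimates up to constant factors suffice, and the anisotropy of the lattice is harmless.

\subsection{Bowditch-Sun on the near-critical continuum model}

At the critical temperature of the pure Ising model and for suitably vanishing disorder, Bowditch and Sun \cite{BS} constructed a continuum random-field Ising model; its interfaces were studied by Huang, Papon and Xia \cite{HPX}. That construction perturbs a conformally invariant limit, and no such reference object is available at zero temperature. Our result is closer to the tightness of Liouville first passage percolation \cite{DDDF}, where the normalization is also implicit and the proof also compares easy with hard crossings. We are not aware of an earlier continuum limit, even a subsequential one, for the ground state.

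\section{Strategy of proof}

As in \cite{OP}, and before that in \cite{AS}, we monitor a sub-additive and a super-additive quantity, and the crucial step is to control the first by the second. Here these are two notions of surface tension.

\subsection{Cutting, pasting and contours}\label{SS:tools}

For regions $\Omega$ made of cells, and partitions $\{\Omega_i\}$ of $\Omega$ into such regions,
\begin{align}
H_\Omega(A\cup B)+H_\Omega(A\cap B)&\le H_\Omega(A)+H_\Omega(B),\label{sub}\\
H_\Omega(A)&\ge\textstyle\sum_iH_{\Omega_i}(A).\label{super}
\end{align}
In particular, the gain $N$ of (\ref{gain}), which makes sense for such regions, is sub-additive. A tilde indicates that $\xi$ is replaced by $-\xi$. We put $M:=N+\tilde N$ and note that $|W(Q)|\le M(Q)$.

\medskip

If $X_1,\dots,X_n$ are $\lambda$-Lipschitz functions of $\xi$ with respect to $L^2$, Gaussian concentration gives
\begin{align}\label{conc}
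\PP(\max_i|X_i-\E X_i|\ge t)\le2ne^{-t^2/(2\lambda^2)},\qquad\E\max_i|X_i-\E X_i|\lesssim\lambda\ln^{1/2}(2n).
\end{align}
Every energy that we attach to a square of side $r$ has $\lambda\lesssim r$, and $I$ has $\lambda\lesssim1$. We also use that, by the Cameron-Martin formula and Cauchy-Schwarz,
\begin{align}\label{CM}
\PP(\xi+f\in E)\le\exp({\textstyle\frac12}\|f\|_{L^2}^2)\,\PP(\xi\in E)^{1/2}.
\end{align}

\medskip

The \emph{boundary of $A$ in a rectangle $\Omega$} consists of the edges that separate a cell of $A\cap\Omega$ from a cell of $\Omega\setminus A$, oriented with $A$ on their right. An \emph{arc} is a directed path in this boundary without repeated edges. A \emph{contour} is an arc that is closed or has both ends on $\partial\Omega$. Diameters refer to the maximum norm.

At each interior vertex as many edges enter as leave, and if four edges meet, the two kinds alternate. Hence every arc extends to a contour, and the boundary splits into contours. Moreover each contour $\gamma$, whose length we denote by $|\gamma|$, is the oriented boundary in $\Omega$ of a configuration $U_\gamma\subset\Omega$. For any such splitting,
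\begin{align}\label{split}
1_A={\rm const}+\textstyle\sum_\gamma1_{U_\gamma}\quad\mbox{in }\Omega,\qquad P(A,\Omega)=\sum_\gamma|\gamma|.
\end{align}
If $\Omega$ is a square and $\diam\gamma$ is less than half its side, then one of $U_\gamma$ and $\Omega\setminus U_\gamma$ lies in the bounding box of $\gamma$. We call it $V_\gamma$.

Finally, if the oriented boundary of $U$ in $\Omega$ is part of that of $A$, then checking each edge gives
\begin{align}\label{extract}
H_\Omega(A)=H_\Omega(U)+H_\Omega(A\setminus U)+\tilde H_\Omega(U\setminus A)\ge H_\Omega(U)-M(\Omega).
\end{align}

\subsection{The sub-additive tension \texorpdfstring{$\tau^+$}{tau+} and the super-additive tension \texorpdfstring{$\tau^-$}{tau-}}

For a square $Q$ of dyadic side $r$, with concentric dilates $\lambda Q$, we define the cost of a droplet and (for $r\ge4\delta$) of a crossing:
\begin{align*}
D(Q)&:=\min\{H(B):3Q\subset B\subset5Q\},\\
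S(Q)&:=\min\{H_Q(A):\mbox{$A$ has an arc in $Q$ of diameter $\ge r/4$}\},
\end{align*}
and we set $\tau^+(r):=\E D(Q)/r$ and $\tau^-(r):=\E S(Q)/r$. By (\ref{unit}), $\tau^-\ge-1$ and $\tau^+\ge-25$ for $r\le1$. Taking $B=3Q$, respectively bounding $W$ cell by cell, we have
\begin{align}\label{micro}
\tau^+(r)\le12/\eps\quad\mbox{for all }r,\qquad\tau^-(r)\ge1/(4\eps)-C\quad\mbox{for }r\le2^{11}\delta.
\end{align}

Droplets serve to hide expensive edges. Let
\begin{align*}
Z(Q):=D(Q)+\sum_{Q'\subset5Q}N(Q')\ge0,\quad\mbox{so that}\quad\E Z(Q)\le r(\tau^+(r)+25)\quad\mbox{for }r\le1,
\end{align*}
where the sum runs over the $25$ squares of side $r$ that tile $5Q$. For a finite family $\mathcal E$ of $\rho$-squares, $H^{\mathcal E}$ denotes $H$ with the sides of these squares exempted from the perimeter.

\begin{lemma}\label{L:repair}
For every bounded configuration $A$ there is a configuration $A'$ with $A\subset A'\subset A\cup\bigcup_{Q\in\mathcal E}5Q$ and $H(A')\le H^{\mathcal E}(A)+\sum_{Q\in\mathcal E}Z(Q)$.
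\end{lemma}

Indeed, $H^{\mathcal E}$ still satisfies (\ref{sub}), and it satisfies (\ref{super}) for partitions into $\rho$-squares. Hence if $B$ is the minimizer in $D(Q)$,
\begin{align*}
H^{\mathcal E}(A\cup B)\le H^{\mathcal E}(A)+H^{\mathcal E}(B)-H^{\mathcal E}(A\cap B)\le H^{\mathcal E}(A)+Z(Q).
\end{align*}
We add these droplets one by one. In the end all exempted edges are interior to the resulting set $A'$, so that $H(A')=H^{\mathcal E}(A')$.

\medskip

In particular, let $G$ be a union of $\rho$-squares, and let $\mathcal E$ consist of those which share a side with the complement. We obtain $A$ with $G\subset A\subset G+\Lambda_{2\rho}$ and
\begin{align}\label{fill}
H(A)\le P(G)\max_{Q\subset G}Z(Q)/\rho-W(G).
\end{align}
So cheap droplets would allow us to imitate the sets of Leighton and Shor, and to gain more than (\ref{unit}) permits:

\begin{lemma}\label{L:drop}
$\tau^+(\rho)\ge c\ln^{3/4}(1/\rho)-C$ for dyadic $\rho\in[\delta,1]$.
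\end{lemma}

To see this, we may assume $\rho\ll1$. Let $n$ be the largest power of $2$ not exceeding $\rho^{-1/3}$, and tile a unit square by boxes of side $2n\rho$. By (\ref{LS}) and (\ref{conc}), with probability at least $\frac12$ the central square of side $n\rho$ of a given box contains a set $G\neq\emptyset$ with $W(G)\ge cP(G)\ln^{3/4}n$, while all $\rho$-squares of the box satisfy $Z(Q)/\rho\le\tau^+(\rho)+C\ln^{1/2}n$.

If $\tau^+(\rho)\le\frac c2\ln^{3/4}n$, then on this event (\ref{fill}) yields a configuration inside the box with $H\le-\rho$. Taking the union over the boxes, the expected gain in the unit square would be at least $\frac\rho2(2n\rho)^{-2}\ge\frac18\rho^{-1/3}>1$. This contradicts (\ref{unit}).

\medskip

We turn to $\tau^-$. Let $\Omega$ be a square made of at least $4\times4$ many $\rho$-squares, with $\rho=2^{-k}\ge\delta$. A \emph{window} is a square $\omega\subset\Omega$ made of $4\times4$ of them. We put
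\begin{align*}
\sigma_k:=\min_{\omega}S(\omega)/\rho,\qquad\mu_k:=\max_{\rho\text{-squares }Q\subset\Omega}M(Q)/\rho.
\end{align*}
For a contour $\gamma$ in $\Omega$, let $n_k(\gamma)\ge\diam\gamma/\rho$ be the number of closed $\rho$-squares of $\Omega$ that it meets. Its energy without the coarse part of the field is
\begin{align*}
e_k(\gamma):=\eps^{-1}|\gamma|-W(1_{U_\gamma}-\Pi_k1_{U_\gamma}).
\end{align*}
Clearly,
\begin{align}\label{tv}
P(\Pi_k1_{U_\gamma},\Omega)\le4\rho\,n_k(\gamma).
\end{align}
Cutting $\gamma$ along windows gives the following bound, whose proof is in Section \ref{S:det}.

\begin{lemma}\label{L:contour}
If $\diam\gamma\ge\rho$, then $e_k(\gamma)\ge\rho\,n_k(\gamma)\big(\frac{1}{169}\max\{\sigma_k,0\}-18\mu_k\big)$.
\end{lemma}

Let now $\Omega$ have dyadic side $r\le1$, and extend the long arc of the minimizer in $S(\Omega)$ to a contour $\gamma$. Then $\rho\,n_k(\gamma)\ge r/4$, so that (\ref{tv}) gives $P(\Pi_k1_{U_\gamma})\le20\rho\,n_k(\gamma)$. By (\ref{extract}) and Lemma \ref{L:contour},
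\begin{align*}
S(\Omega)+M(\Omega)\ge\rho\,n_k(\gamma)\big({\textstyle\frac1{169}}\sigma_k-18\mu_k-20I(\Omega,\rho)\big).
\end{align*}
The l.~h.~s.~is non-negative, and therefore $\sigma_k\lesssim\mu_k+I(\Omega,\rho)+(S(\Omega)+M(\Omega))/r$. We take expectations and use (\ref{unit}), (\ref{LS}) and (\ref{conc}). With $r'=4\rho$ this yields:

\begin{lemma}\label{L:super}
$\tau^-(r')\lesssim\tau^-(r)+2+\ln^{3/4}(r/r')$ for dyadic $4\delta\le r'\le r\le1$.
\end{lemma}

\subsection{Connecting \texorpdfstring{$\tau^+$}{tau+} to \texorpdfstring{$\tau^-$}{tau-}}

By concentration, prescribing the end points of a crossing up to $r/256$ only costs $O(r)$. Mirror images of such a crossing then fit together to a closed curve, up to small gaps, which we hide under droplets of size $r/256$. The number of gaps does not depend on their size. This is the source of the contraction in the next lemma, proved in Section \ref{S:det}.

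\begin{lemma}\label{L:rsw}
$\tau^+(2r)\le128\,\tau^-(r)+\frac12\tau^+(2^{-8}r)+C$ for dyadic $r\in[2^8\delta,1]$.
\end{lemma}

We iterate this along $r_j=2^{-9j}r$ until $4\delta\le r_j<2^{11}\delta$, where (\ref{micro}) gives $\tau^+(2r_j)\lesssim\tau^-(r_j)+2$. By Lemma \ref{L:super}, $\tau^-(r_j)\lesssim\tau^-(r)+2+j$, which is summable against $2^{-j}$. Together with Lemma \ref{L:drop} we obtain, for dyadic $r\in[4\delta,1]$,
\begin{align}\label{connect}
\tau^+(2r)\lesssim\tau^-(r)+2\qquad\mbox{and}\qquad\tau^-(r)\ge c\ln^{3/4}(1/r)-C.
\end{align}

\subsection{Coarse-graining the Hamiltonian}\label{SS:good}

Fix a dyadic square $\Omega$. We only consider levels $k_\Omega\le k\le\log_2L$, with $k_\Omega$ large depending on $\Omega$; in particular $\Omega$ is made of at least $4\times4$ many $2^{-\lfloor k_\Omega/2\rfloor}$-squares. We call $k$ \emph{good} if
\begin{align}\label{good}
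\sigma_k\ge c_1k^{3/4},\qquad\mu_k\le\theta k^{3/4},\qquad\max_QI(Q,2^{-k})\le\theta k^{3/4},
\end{align}
where $Q$ runs over the $2^{-k'}$-squares of $\Omega$, and $k':=\lceil(1-\kappa)k\rceil$.

The three constants are universal and are chosen in the following order. First, $c_1$ is so small that $\E S(\omega)\ge2c_1k^{3/4}2^{-k}$, which is possible by (\ref{connect}). Next, $\theta\ll c_1$. Finally, $\kappa$ is so small that $\E I(Q,2^{-k})\le\frac\theta2k^{3/4}$, which is possible by (\ref{LS}). Let $k_0\ge k_\Omega$ be minimal such that all levels from $k_0$ to $\log_2L$ are good. There are $O(4^k)$ squares on level $k$, so (\ref{conc}) gives
\begin{align}\label{tail}
\PP(k_0>k)\le C_\Omega\exp(-ck^{3/2}).
\end{align}

For $k_0\le k\le\log_2L$ and any $V\subset\Omega$ we have
\begin{align}\label{crude}
|W(\Pi_k1_V)|\le\theta k^{3/4}2^k|V|,\qquad P(\Pi_k1_V,\Omega)\le4\cdot2^k|V|.
\end{align}
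Consider a contour with $2^{-j}\le\diam\gamma<2^{1-j}$ and $j\ge k_0$, so that $|V_\gamma|\le4\cdot4^{-j}$. We apply Lemma \ref{L:contour} on level $j$ to both orientations of $\gamma$ and use (\ref{crude}):
\begin{align}\label{small}
\eps^{-1}|\gamma|-|W(V_\gamma)|\gtrsim c_1j^{3/4}2^{-j}.
\end{align}
In view of (\ref{split}), this implies
\begin{align}\label{nobubble}
H_\Omega(V),\,\tilde H_\Omega(V)>0\quad\mbox{for configurations $\emptyset\neq V\subset\Omega$ of diameter $<2^{1-k_0}$.}
\end{align}

\begin{lemma}\label{L:main}
Let $k_0\le k\le\log_2L$, and split the boundary of a configuration $A\subset\Omega$ into contours. Then
\begin{align}\label{main}
H_\Omega(A)+W(\Pi_k1_A)\gtrsim c_1k^{3/4}\Big(P(\Pi_k1_A,\Omega)+2^{-k}\sum_{\diam\gamma\ge2^{-k}}n_k(\gamma)\Big).
\end{align}
\end{lemma}

Indeed, by (\ref{split}) the l.~h.~s.~equals $\sum_\gamma e_k(\gamma)$, and $P(\Pi_k1_A,\Omega)\le\sum_\gamma P(\Pi_k1_{U_\gamma},\Omega)$. So it is enough to treat a single contour. If $\diam\gamma\ge2^{-k}$, we use Lemma \ref{L:contour} and (\ref{tv}). Otherwise $2^{-j}\le\diam\gamma<2^{1-j}$ with $j>k$. Then (\ref{small}) and (\ref{crude}) give $e_k(\gamma)\gtrsim c_1k^{3/4}2^{-j}$ and $P(\Pi_k1_{U_\gamma},\Omega)\le16\cdot2^{-j}$.

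\medskip

The same inequality can be turned against itself to bound the coarse perimeter.

\begin{lemma}\label{L:reg}
Let $A\subset\Omega$ with $H_\Omega(A)\le E$, where $E\ge0$. For $k_0\le k\le\log_2L$, the bracket in (\ref{main}) is $\lesssim k^C(E+|\Omega|4^{k_0})$. Moreover, for all $k\ge k_0$,
\begin{align}\label{besov}
\|1_A-\Pi_k1_A\|_{L^1}\lesssim2^{-k}k^C(E+|\Omega|4^{k_0}).
\end{align}
\end{lemma}

For the proof, put $u_k:=\Pi_k1_A$ and $x_k:=H_\Omega(A)+W(u_k)$. On a $2^{-k'}$-square $Q$, the function $u_k-u_{k'}$ has mean zero. Hence $P((u_k-u_{k'})1_Q)\lesssim P(u_k,Q)$ by the trace and Poincar\'e inequalities. The last condition in (\ref{good}) and (\ref{main}) then give
\begin{align*}
x_k-x_{k'}\le C\theta k^{3/4}P(u_k,\Omega)\le{\textstyle\frac12}x_k,\quad\mbox{that is,}\quad x_k\le2x_{k'}.
\end{align*}
After $\lesssim\ln k$ iterations we reach an index $j<k_0$, where $x_j\le E+|\Omega|2^{k_0}\mu_{k_0}\le E+|\Omega|4^{k_0}$. In view of (\ref{main}), this proves the first claim. The second follows by summing $\|u_j-u_{j-1}\|_{L^1}\lesssim2^{-j}P(u_j,\Omega)$ over $k<j\le\log_2L$.

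\subsection{The tension is used up on the unit scale}

So far we only used the first half of (\ref{unit}). The second half gives the matching upper bound.

\begin{lemma}\label{L:tension}
There is a universal dyadic $r_*\le\frac1{16}$ such that $\tau^\pm(r)\sim\ln^{3/4}(1/r)$ for dyadic $r\le r_*$, where $r\ge\delta$ for $\tau^+$ and $r\ge4\delta$ for $\tau^-$.
\end{lemma}

Let $\Omega=\Lambda_1$, which has side $2$, and remove the mean of the noise by setting $W^0(A):=W(A)-\frac14|A|W(\Omega)$. Since $W^0(\Omega)=0$, (\ref{split}) gives
\begin{align}\label{mean}
H_\Omega(A)+{\textstyle\frac14}|A|W(\Omega)=\sum_\gamma\big(\eps^{-1}|\gamma|-W^0(U_\gamma)\big).
\end{align}
Given a small universal $\eta$, fix a universal $k$ such that $k_0\le k$ and $|W(\Omega)|\le2^{k/2}$ hold with probability at least $1-\eta$. On this event, and for $k$ large, (\ref{small}) and $|V_\gamma|\le2^{-k}\diam\gamma$ show that the terms with $\diam\gamma<2^{-k}$ are non-negative.

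For the other terms we use Lemma \ref{L:contour} and $|W^0(\Pi_k1_{U_\gamma})|\le8\cdot2^k\mu_k$. They are non-negative as soon as $\sigma_k$ exceeds a constant that only depends on $k$. If $\tau^-(2^{2-k})$ were larger than a suitable universal constant, this would happen with probability at least $1-\eta$, by (\ref{conc}).

Then (\ref{mean}) would give $N(\Omega)\le\max\{W(\Omega),0\}$ with probability at least $1-2\eta$. By sub-additivity, (\ref{unit}) and (\ref{conc}), we have $\E N(\Omega)^2\lesssim1$. Hence
\begin{align*}
\E N(\Omega)\le2(2\pi)^{-1/2}+C\sqrt\eta\le2,
\end{align*}
in contradiction to (\ref{unit}). Thus $\tau^-(2^{2-k})\lesssim1$. Lemma \ref{L:super} now gives the upper bound on $\tau^-$. That on $\tau^+$ follows from (\ref{connect}), and for $r<8\delta$ from (\ref{micro}). The lower bounds are Lemma \ref{L:drop} and (\ref{connect}).

\medskip

Once the tension is of order one on the unit scale, the argument of Aizenman and Wehr no longer sees $\eps$. The details are in Section \ref{S:det}.

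\begin{lemma}\label{L:aw}
For integers $r\ge1$ and $R\ge2r$, and with $m:=m(r)$,
\begin{align*}
m(r)-m(2R)\ge{\textstyle\frac18}m\exp(-C/m^2)-Cr/R.
\end{align*}
\end{lemma}

\subsection{Compactness and proof of the theorems}

We start with Theorem \ref{T:3}. Part (a) is Lemma \ref{L:main}. For (b), we add to (\ref{good}) the condition $\max_QZ(Q)\le Ck^{3/4}2^{-k}$, the maximum being over the $2^{-k}$-squares of $\Omega$. By Lemma \ref{L:tension} and (\ref{conc}), this does not affect (\ref{tail}), and we conclude by (\ref{fill}).

\medskip

We turn to Theorem \ref{T:2}. The relation $\ln L\sim\eps^{-4/3}$ follows by comparing Lemma \ref{L:tension} with (\ref{micro}). For (\ref{ir}), fix $m_0\in(0,1)$. By Lemma \ref{L:aw}, as long as $m(r)\ge m_0$, multiplying $r$ by about $\exp(C/m_0^2)$ lowers $m$ by at least $\exp(-C/m_0^2)$. So $m(R)\le m_0$ once $\ln R\ge\exp(C/m_0^2)$.

For (\ref{uv}), note that by symmetry $1-m(R)=2\PP([0,\delta]^2\subset A^-_{\Lambda_R})$. Since $H(A^-_{\Lambda_R})\le0$, (\ref{nobubble}) with $\Omega=\Lambda_1$ shows that $A^-_{\Lambda_R}$ is empty if $R<2^{-k_0}$. So (\ref{tail}) gives the upper bound on $1-m(R)$.

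For the lower bound, let $\rho=R/8$, $Q=[0,\rho]^2$ and $A=A^-_{\Lambda_{R/2}}[\xi+t1_Q]$. Comparing $A$ with the minimizer in $D(Q)$ gives $t|Q\setminus A|\le D(Q)+N(\Lambda_{R/2})$, so that
\begin{align}\label{push}
t\,\E|Q\setminus A|\le\rho(\tau^+(\rho)+8).
\end{align}
For $t=2(\tau^+(\rho)+8)/\rho$, some cell of $Q$ thus lies in $A$ with probability at least $\frac12$. By (\ref{CM}) and Lemma \ref{L:tension}, this cell lies in $A^-_{\Lambda_{R/2}}[\xi]$ with probability at least $\exp(-C\ln^{3/2}\frac1R)$. The translate of $\Lambda_R$ to this cell contains $\Lambda_{R/2}$, and we conclude by monotonicity.

\medskip

Next we prove Theorem \ref{T:4}. For a dyadic square $\Lambda$ and $f\in L^1(\Lambda)$ consider
\begin{align*}
F_\eps(f):=\max_{A\subset\Lambda}\Big(\int_Af-H(A)\Big)\ge0.
\end{align*}
Its expectation is bounded in $\eps$, by (\ref{super}) and (\ref{unit}). Its gradient with respect to $\xi$ is $1_A$, where $A$ is the maximizer. Since $H(A)\le\|f\|_{L^1}$, Lemma \ref{L:reg} with $\Omega=3\Lambda$ shows that this gradient stays close to a finite-dimensional space. This implies compactness, in the spirit of \cite{DMN}.

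Precisely, let $\mathcal F_k$ be generated by the $W(Q)$ for the $2^{-k}$-squares $Q\subset\Lambda$. The Gaussian Poincar\'e inequality, applied conditionally on $\mathcal F_k$, gives
\begin{align*}
\E\big(F_\eps(f)-\E[F_\eps(f)|\mathcal F_k]\big)^2\le\E\|1_A-\Pi_k1_A\|_{L^2}^2\le\E\|1_A-\Pi_k1_A\|_{L^1}.
\end{align*}
By (\ref{besov}) and (\ref{tail}), the r.~h.~s.~tends to $0$ as $k\uparrow\infty$, uniformly in $\eps$. For fixed $k$, the conditional expectations are uniformly Lipschitz functions of finitely many Gaussians, with bounded means. By Arzel\`a-Ascoli, $\{F_\eps(f)\}_\eps$ is therefore precompact in $L^2(\PP)$. Note also that $F_\eps$ is $1$-Lipschitz in $f\in L^1$. A diagonal argument gives a subsequence along which, almost surely, $F_\eps(f)\to F(f)$ for all $\Lambda$ and all $f$.

\medskip

This implies $\Gamma$-convergence, because $|A\triangle B|$ is affine in $1_A$. Indeed, the regularizations
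\begin{align*}
H^\lambda(B):=\min_{A\subset\Lambda}\big(H(A)+\lambda|A\triangle B|\big)=\lambda|B|-F_\eps\big(\lambda(2\cdot1_B-1)\big)
\end{align*}
converge for every measurable $B\subset\Lambda$ and every $\lambda>0$, and we put
\begin{align*}
\mathcal H_\Lambda(B):=\sup_\lambda\lim_\eps H^\lambda(B).
\end{align*}
The lower bound in the definition of $\Gamma$-convergence follows from $H(A)\ge H^\lambda(B)-\lambda|A\triangle B|$. If $\mathcal H_\Lambda(B)<\infty$, the minimizers in $H^\lambda(B)$, with $\lambda\uparrow\infty$ slowly, form a recovery sequence, since they satisfy $H(A)\le H^\lambda(B)$ and $\lambda|A\triangle B|\le H^\lambda(B)+F_\eps(0)$. The limit depends only on $\xi|_\Lambda$. Property (\ref{shift}) holds on the lattice, and it survives because $A\mapsto\int_Af$ is continuous.

\medskip

By (\ref{tail}) and Fatou's lemma, there is almost surely a further random subsequence along which $k_0$ is bounded. Along it, sets of bounded energy are precompact in $L^1$, by (\ref{besov}). Hence $\mathcal H_\Lambda$ has compact sublevel sets, and $F(f)=\max_A(\int_Af-\mathcal H_\Lambda(A))$.

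Both parts of Theorem \ref{T:3} pass to the limit for all large $k$. Part (b) shows that $\mathcal H_\Lambda$ is finite on a dense family. Part (a) is combined with the following fact, which we prove in the appendix. It says that no single set of finite perimeter attains the Leighton-Shor rate.

\begin{lemma}\label{L:bv}
Almost surely, $W(\Pi_ku)=o(k^{3/4})$ as $k\uparrow\infty$ for all compactly supported $u\in BV(\R^2)$ simultaneously.
\end{lemma}

If $A$ has finite energy and finite perimeter, (\ref{low}) and Lemma \ref{L:bv} give $P(\Pi_k1_A,3\Lambda)\to0$. So $1_A$ is constant on $3\Lambda$, and $A$ is null.

\medskip

For a dyadic square $Q\subset\Lambda$, the convex function $t\mapsto F(t1_Q)$ is differentiable at almost every $t$. As changing $t$ amounts to a Cameron-Martin shift, it is almost surely differentiable at $t=0$. So all minimizers of $\mathcal H_\Lambda$ have the same volume in every such $Q$, which means that there is only one. By convexity, $|A^-_\Lambda\cap Q|$ converges to that volume along the whole subsequence. Thus the indicator of $A^-_\Lambda$ converges weakly, and therefore strongly, to the indicator of the minimizer.

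A cell of $\Lambda_{R/2}$ lies in $A_\eps\setminus A^-_{\Lambda_R}$ with probability at most $m(R/2)$, and this is uniformly small by (\ref{ir}). Hence $A_\eps$ converges in probability in $L^1_{\rm loc}$ to the increasing limit $A_*$ of the minimizers of $\mathcal H_{\Lambda_R}$. After passing to a further subsequence, the convergence is almost sure.

\medskip

We now prove the rest of Theorem \ref{T:1}. The symmetries in (i) hold on the lattice, for translations by multiples of $\delta$. They pass to the limit for all dyadic translations. They extend to all translations because translations act continuously in probability on measurable functions of $\xi$. The events that $A_*$ is null, and that its complement is null, are disjoint, equally likely and translation invariant. By ergodicity both have probability zero.

For the remaining claims, fix a dyadic square $\Omega$ of dyadic side $\le r_*$, and write $A=A_\eps$. We need two consequences of minimality. First, let $B$ be the minimizer in $D(\Omega)$. Since $A\cup B$ is not better than $A$, (\ref{sub}) gives $H(A\cap B)\le H(B)$, and then (\ref{super}) gives
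\begin{align}\label{local}
H_\Omega(A)\le Z(\Omega),\quad\mbox{where}\quad\E Z(\Omega)\le C_\Omega.
\end{align}
Second, $A$ has no contour of diameter $<2^{1-k_0}$ that avoids $\partial\Omega$. Indeed, with $V=V_\gamma$ and depending on the orientation, the identity in (\ref{extract}) takes one of the forms
\begin{align*}
H_\Omega(A)&=H_\Omega(A\setminus V)+H_\Omega(V)+\tilde H_\Omega(V\setminus A),\\
H_\Omega(A)&=H_\Omega(A\cup V)+\tilde H_\Omega(V)+H_\Omega(V\cap A).
\end{align*}
By (\ref{nobubble}), either one contradicts minimality. Consequently,
\begin{align}\label{large}
\mbox{every contour of $A$ in $\Omega$ that meets $\frac12\Omega$ has diameter $\ge2^{-k_0}$.}
\end{align}

By Fatou's lemma, $k_0$ and $Z(\Omega)$ are almost surely bounded along a random subsequence. Along it, Lemma \ref{L:reg} and (\ref{large}) show that $\partial A_\eps\cap\frac12\Omega$ meets $O(2^kk^C)$ many $2^{-k}$-squares. An open set that meets $\partial A_*$ also meets $\partial A_\eps$ for small $\eps$, by the convergence in $L^1_{\rm loc}$. This proves (ii), and one half of the Hausdorff convergence.

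For the other half, let $k_1,E$ be constants, and suppose that $k_0\le k_1$, that $Z(\Omega)\le E$, and that $\partial A_\eps$ meets $\frac12\Omega$. Then (\ref{main}), (\ref{local}) and (\ref{large}) give, for $k_1\le k\le\log_2L$,
\begin{align*}
ck^{3/4}2^{-k_1}\le E+W(\Pi_k1_{A_\eps\cap\Omega}).
\end{align*}
If $\partial A_*$ misses $\Omega$, the last term tends to $0$ or to $W(\Omega)$ as $\eps\downarrow0$, for every fixed $k$. For large $k$ this is a contradiction. Since $k_0$ and $Z(\Omega)$ are tight, the probability that $\partial A_\eps$ meets $\frac12\Omega$ while $\partial A_*$ misses $\Omega$ tends to zero, as desired.

Finally, (\ref{main}) and (\ref{local}) pass to the limit along the random subsequence: for some $E<\infty$ and all large $k$,
\begin{align*}
ck^{3/4}P(\Pi_k1_{A_*},\Omega)\le E+W(\Pi_k1_{A_*\cap\Omega}).
\end{align*}
If $P(A_*,\Omega)<\infty$, Lemma \ref{L:bv} shows as before that $1_{A_*}$ is constant in $\Omega$. This is (iii).

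\medskip

We conclude with Corollary \ref{C:1}. Part (i) is contained in Theorem \ref{T:2}. In (ii), the additional term adds the constant $t=hL/\eps$ to $\xi$. If $t\to0$, the laws of $\xi$ and $\xi+t$ on $\Lambda_R$ merge in total variation for fixed $R$. Every ground state lies between $A^-_{\Lambda_R}$ and $A^+_{\Lambda_R}$, so the claim follows from (\ref{ir}) and symmetry. If $t\to\infty$, it follows from (\ref{push}) with $\rho=r_*$, monotonicity and stationarity. For (iii), Theorem \ref{T:1} reduces the claim to the same one for a fixed measurable function $A_*$ of $\xi$. There it is the strong continuity of the Ornstein-Uhlenbeck semigroup.

\section{Additional details}\label{S:det}

{\sc Proof of Lemma \ref{L:contour}.}
Write $U=U_\gamma$ and $n=n_k(\gamma)$. For each $\rho$-square $Q$ met by $\gamma$, choose a window $\omega_Q\supset3Q\cap\Omega$ and a vertex $x\in Q$ of $\gamma$. Either $\gamma$ stays at distance $<\rho$ from $x$, or we follow it forwards or backwards from $x$ until it first reaches distance $\rho$. In both cases we find an arc of $U$ in $\omega_Q$ of diameter $\ge\rho$. Hence $H_{\omega_Q}(U)\ge\rho\,\sigma_k$.

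Since $\omega_Q\subset7Q$, the window $\omega_Q$ overlaps $\omega_{Q'}$ for at most $169$ squares $Q'$. If $\sigma_k>0$, we select at least $n/169$ of these windows with disjoint interiors; otherwise we select none. We apply (\ref{super}) to the partition of $\Omega$ into the selected windows and the remaining $\rho$-squares, and we use
\begin{align*}
e_k(\gamma)=H_\Omega(U)+\sum_Q\frac{|U\cap Q|}{|Q|}W(Q).
\end{align*}
A remaining square that is not met by $\gamma$ contributes exactly $0$. Each of the at most $n$ remaining squares that are met contributes at least $-2M(Q)$. Each of the at most $16n$ squares inside selected windows contributes at least $-M(Q)$ to the last sum. Adding up gives the claim.
\qed

\medskip

{\sc Proof of Lemma \ref{L:rsw}.}
Put $\rho=2^{-8}r$, and let $\Omega=[0,r]^2$.

\emph{Step 1: a crossing with prescribed ends.} Divide $\Omega$ into eight vertical strips of width $r/8$, and also into eight horizontal ones. The long arc of the minimizer $A$ in $S(\Omega)$ crosses one of these strips $T$ from one long side to the other. We keep a part of the arc that touches these sides only at its ends, and erase its loops. This leaves a simple directed path in the boundary of $A$ in $T$. Let $U\subset T$ be the part to the right of this path. By (\ref{super}), (\ref{extract}) and the sub-additivity of $M$,
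\begin{align*}
S(\Omega)\ge H_T(U)-\sum_QM(Q),
\end{align*}
where the sum is over the $64$ many $\frac r8$-squares of $\Omega$. Its expectation is at most $16r$.

Up to a symmetry of the lattice, the strip is $T=[0,r/8]\times[0,r]$, and $U$ is the part below a simple path of interior edges that runs from $\{0\}\times J$ to $\{r/8\}\times J'$ and touches the vertical sides only at its ends. Here $J$ and $J'$ belong to the $256$ intervals of length $\rho$ that tile $[0,r]$. Let $X_{J,J'}$ be the minimum of $H_T$ over these sets $U$. The number of choices of strip, symmetry, $J$ and $J'$ is a universal constant. So by (\ref{conc}) there are deterministic $J,J'$ with
\begin{align}\label{cross}
\E X_{J,J'}\le r(\tau^-(r)+C).
\end{align}

\emph{Step 2: one side of a droplet.} Let $Q$ be a $2r$-square and $\Omega':=4Q$. Divide the top band of $\Omega'$, of size $8r\times r$, into $64$ translates of $T$. In these we take the minimizers of the problem (\ref{cross}) and of its mirror image $X_{J',J}$, alternately. Let $V_1$ be their union with the part of $\Omega'$ below the band.

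Each minimizer contains the bottom row of cells of its strip and no cell of the top row. On a line between two strips, the two paths end in the same interval. So the boundary of $V_1$ on that line lies in one deterministic side of a $\rho$-square. We rotate this construction to get $V_2,V_3,V_4$, and we collect these $\rho$-squares, at most $256$ of them, in a family $\mathcal E$. Since $W$ has mean zero on the deterministic part of $V_i$,
\begin{align*}
\E H^{\mathcal E}_{\Omega'}(V_i)\le64\,r(\tau^-(r)+C).
\end{align*}

\emph{Step 3: closing up.} The set $V:=V_1\cap V_2\cap V_3\cap V_4$ contains $3Q$ and does not touch $\partial\Omega'$. We apply (\ref{sub}) three times, and bound the energy of each union from below by (\ref{super}):
\begin{align*}
H^{\mathcal E}(V)=H^{\mathcal E}_{\Omega'}(V)\le\sum_{i=1}^4H^{\mathcal E}_{\Omega'}(V_i)+3\sum_{\rho\text{-squares }Q'\subset\Omega'}N(Q').
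\end{align*}
By (\ref{unit}), the last sum has expectation $\lesssim r$. Lemma \ref{L:repair} turns $V$ into a competitor for $D(Q)$. Hence
\begin{align*}
2r\,\tau^+(2r)\le256\,r\,\tau^-(r)+256\,\rho\,(\tau^+(\rho)+25)+Cr,
\end{align*}
which is the claim.
\qed

\medskip

{\sc Proof of Lemma \ref{L:aw}.}
Let $F^\pm$ be the maxima of $W(A\cap\Lambda_R)-\eps^{-1}P(A)$, attained by $A^\pm_{\Lambda_R}$. Let $\rho=r_*$ and $\Lambda'=\Lambda_{R-2\rho}$, and let $\mathcal E$ consist of the $\rho$-squares of $\Lambda'$ that touch $\partial\Lambda'$. Lemma \ref{L:repair}, applied to $A^+_{\Lambda_R}\cap\Lambda'$, produces a competitor for $F^-$. Together with (\ref{super}) this gives
\begin{align*}
F^+-F^-\le Y:=\sum_{Q\in\mathcal E}Z(Q)+\sum_{\rho\text{-squares }Q\subset\Lambda_R\setminus\Lambda'}N(Q).
\end{align*}
By Lemma \ref{L:tension}, $\E Y\lesssim R$. Since $F^+-F^-$ is odd in $\xi$, we also have $F^+-F^-\ge-\tilde Y$. Neither $Y$ nor $\tilde Y$ depends on the noise in $\Lambda_{R/2}$.

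Let $\phi$ be the fraction of the cells of $\Lambda_{R/2}$ that lie in $A^+_{\Lambda_R}\setminus A^-_{\Lambda_R}$, and let $g:=R^{-1}1_{\Lambda_{R/2}}$, which has unit norm in $L^2$. The derivative of $(F^+-F^-)[\xi+tg]$ in $t$ is $R\,\phi[\xi+tg]$, so that
\begin{align}\label{int}
\int_\R dt\,\E\phi[\xi+tg]\le\E(Y+\tilde Y)/R\le C_1.
\end{align}

Define $\phi_r$ like $\phi$, but for each cell use the corresponding translate of $\Lambda_r$ in place of $\Lambda_R$. By monotonicity, $\phi\le\phi_r$ and $\E\phi\ge m(2R)$. Moreover $\E\phi_r=m$, and $\phi_r$ has variance $\lesssim(r/R)^2$, being an average of variables with range of dependence $2r$. Hence
\begin{align*}
\PP(\phi<m/2)\le q:=\frac2m\big(m-m(2R)+Cr/R\big).
\end{align*}
Let $t_0:=4C_1/m$. If $q\le\frac14\exp(-t_0^2)$, then (\ref{CM}) gives $\E\phi[\xi+tg]\ge m/4$ for $|t|\le t_0$, which contradicts (\ref{int}). So $q>\frac14\exp(-t_0^2)$, and this is the claim.
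\qed

\begin{appendix}

\section{An auxiliary lemma}

{\sc Proof of Lemma \ref{L:bv}.}
We show that the seminorm
\begin{align*}
[u]:=\limsup_{k\uparrow\infty}k^{-3/4}|W(\Pi_ku)|
\end{align*}
vanishes on compactly supported $u\in BV$. As in \cite{OP}, we exploit that white noise is invariant in law under anisotropic changes of variables. Throughout, $\|\cdot\|$ is the total mass of a measure.

\medskip

\emph{Step 1: an anisotropic bound.} We claim that almost surely, for all $u$, all $\lambda\in\mathbb N$ and all unit vectors $\nu$,
\begin{align}\label{aniso}
[u]\le C_0\big(\lambda^{-1}\|\partial_\nu u\|+\lambda\|\partial_{\nu^\perp}u\|\big),
\end{align}
with $C_0$ universal. By continuity, countably many $\nu$ suffice, so we may fix $\lambda$ and $\nu$. Let $T$ be the area-preserving matrix with columns $\lambda^{-1}\nu$ and $\lambda\nu^\perp$. Let $\Pi^T_k$ be averaging over the images under $T$ of the $2^{-k}$-squares.

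We apply (\ref{LS}), (\ref{conc}) and Borel-Cantelli to the white noise $\xi\circ T$, on a sequence of squares that exhausts the plane. Since $P(\Pi_kv)\le P(v)$, we obtain
\begin{align*}
\limsup_{k\uparrow\infty}k^{-3/4}|W(\Pi_k^Tu)|\le C_0P(u\circ T),
\end{align*}
and this is the r.~h.~s.~of (\ref{aniso}).

It remains to compare $\Pi_k^T$ with $\Pi_k$. Let $\Pi_k'$ be averaging over the common refinement of the two tilings; each tile is cut into at most $C_T$ pieces. Almost surely, for every bounded region and all large $k$, its pieces $E$ satisfy $|W(E)|\lesssim(k|E|)^{1/2}$. Denote averages by $u_E$ and $u_Q$. By Cauchy-Schwarz and the Sobolev-Poincar\'e inequality,
\begin{align*}
|W(\Pi_k'u-\Pi_ku)|&\lesssim k^{1/2}\sum_Q\sum_{E\subset Q}|E|^{1/2}|u_E-u_Q|\\
&\le C_Tk^{1/2}\sum_Q\|u-u_Q\|_{L^2(Q)}\le C_T'k^{1/2}P(u).
\end{align*}
The same holds with $\Pi_k^T$ in place of $\Pi_k$. Since $k^{1/2}=o(k^{3/4})$, this proves (\ref{aniso}).

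\medskip

\emph{Step 2: smooth functions.} For fixed smooth and compactly supported $u$, the sequence $W(\Pi_ku)$ is an $L^2$-bounded martingale, so that $[u]=0$ almost surely. By (\ref{aniso}), $[\cdot]$ is continuous with respect to the $W^{1,1}$ norm, which is separable. So almost surely it vanishes on all such $u$.

\medskip

\emph{Step 3: localization.} Fix $u\in BV$ and $\lambda$. We approximate the direction of $\nabla u$ in $L^1(|\nabla u|)$ by a continuous vector field. This yields unit vectors $\nu_i$ and a finite smooth partition of unity $\{\chi_i\}$ on a neighborhood of the support of $u$, with
\begin{align*}
\sum_i\|\chi_i\partial_{\nu_i^\perp}u\|\le\lambda^{-2}.
\end{align*}
Let $u_\eta$ be the mollification of $u$ on scale $\eta$. By Step 2,
\begin{align*}
[u]=[u-u_\eta]\le\sum_i[\chi_i(u-u_\eta)].
\end{align*}
We apply (\ref{aniso}) with $\nu=\nu_i$ to each summand and let $\eta\downarrow0$. The terms in which the derivative falls on $\chi_i$ vanish, because $u_\eta\to u$ in $L^1$. For the others we use $\limsup_\eta\|\chi_i\partial_\nu u_\eta\|\le\|\chi_i\partial_\nu u\|$. We obtain $[u]\le2C_0\lambda^{-1}(\|\nabla u\|+1)$, and $\lambda$ was arbitrary.
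\qed

\end{appendix}

\end{document}
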